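\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\dsp}{\displaystyle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Kp}{K_{\mathrm p}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}

\numberwithin{equation}{section}

\begin{document}

\title{The final evolution of the 3-D Vlasov-Poisson system with point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the large time behaviour of solutions with bounded kinetic energy of the three-dimensional Vlasov-Poisson system with $N\geq0$ point charges. The interactions may have any sign, and no smallness or symmetry is assumed. In particular all compactly supported classical solutions of the gravitational system are covered. We prove that the mass distribution converges in the variable $x/t$. The matter splits into at most countably many clusters and a diffuse part, and the potential energy concentrates in the clusters. If the energy is conserved, each cluster satisfies the virial theorem and the following alternative holds. Either some cluster stays bound forever, or the potential energy decays in the mean at least like $t^{-2/3}\log^2t$ and almost every particle moves as $at+O(t^{2/3}\log^2t)$. The decay exponent $2/3$ is optimal. This is a counterpart, for continuous matter, of the Marchal--Saari theorem on the $N$-body problem.
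\end{abstract}

\section{Introduction}

This paper concerns the behaviour as $t\to\infty$ of a continuous medium with phase space density $f=f(x,v,t)$, coupled by Coulomb or Newton forces to $N\geq0$ point particles with positions $\xi_\alpha$, masses $m_\alpha>0$ and charges $e_\alpha\neq0$. With $k(x)=x/|x|^3$ and a coupling constant $\gamma\neq 0$, the equations are
\begin{equation}
\label{eq:system}
\begin{cases}
\dsp \partial_tf+v\cdot\nabla_xf+\gamma\,(k*\sigma)\cdot\nabla_vf=0,\\[0.4em]
\dsp \rho=\int_{\R^3}f\,dv,\qquad \sigma=\rho+\sum_{\alpha=1}^Ne_\alpha\delta_{\xi_\alpha},\\[0.4em]
\dsp m_\alpha\ddot\xi_\alpha=\gamma e_\alpha\Big((k*\rho)(\xi_\alpha)+\sum_{\beta\neq\alpha}e_\beta\,k(\xi_\alpha-\xi_\beta)\Big).
\end{cases}
\end{equation}
For $\gamma>0$ and $e_\alpha>0$ this is the repulsive plasma-charge model of Marchioro, Miot and Pulvirenti \cite{MMP}. For $\gamma>0$ and $e_\alpha<0$ it is the attractive plasma-charge model, which describes electrons around nuclei. For $\gamma<0$ and $e_\alpha=m_\alpha$ it describes a stellar system with point masses.

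\medskip

For $N=0$ the Cauchy problem was solved for both signs in \cite{Pf}, \cite{Sc}, \cite{LP}. Repulsive point charges were included in \cite{MMP} and \cite{DMS}. For attractive point charges, global solutions were constructed in \cite{CMMP} in the plane, and global weak solutions in \cite{CZW} in space. See \cite{Wu} for a recent account.

What these solutions eventually do is understood mainly near special states. Small solutions disperse and undergo modified scattering, near vacuum \cite{BD}, \cite{IPWW} and near a repulsive point charge \cite{PW}, \cite{PWY}. Near an attractive point mass there are results for small spherically symmetric data \cite{KW}, \cite{CL}. A large class of steady galaxies is orbitally stable \cite{LMR}. For general data and repulsive forces, the decay of the potential energy was proved in \cite{IR} and \cite{Pe}. For general data and gravitational forces, the conservation laws show that the potential energy cannot decay if the total energy is negative, and that the moment of inertia grows like $t^2$ if the energy in the centre of mass frame is positive \cite{DSS}, \cite{Re}. To our knowledge there was no convergence theorem for arbitrary solutions in the presence of attraction.

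\medskip

For finitely many bodies such a theorem is classical. After the work of Chazy \cite{Ch} and Pollard \cite{Po}, Marchal and Saari \cite{MS} proved that a global solution of the Newtonian $N$-body problem either expands faster than linearly or satisfies $\xi_\alpha(t)=a_\alpha t+O(t^{2/3})$. The bodies then form clusters according to the values of $a_\alpha$. In $N$-body scattering theory, asymptotic velocities were constructed by Derezi\'nski \cite{De}, \cite{DG} by means of a convex function due to Graf \cite{Gr}, and they are the first step towards asymptotic completeness. These proofs use the fact that finitely many particles can be separated into groups by empty gaps. A continuous medium has no gaps, and it may contain infinitely many bound lumps, of all masses and sizes, which merge, break up or evaporate.

\medskip

We prove that the picture of Marchal and Saari nevertheless survives at the level of the mass distribution. The results, stated precisely in Theorems \ref{thm:vel}--\ref{thm:alt}, are the following.
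\begin{itemize}
\item For every solution with bounded kinetic energy, the distribution of $x/t$ converges to a measure $\nu_\infty$. Every point particle has an asymptotic velocity. The atoms of $\nu_\infty$ are the \emph{clusters}, and the potential energy outside them tends to zero.
\item If the energy is conserved, the time averages of the kinetic and potential energies converge. Outside the clusters the velocity approaches $x/t$ in the mean, and each cluster obeys the virial theorem.
\item Total evaporation is never slow. Either a cluster stays bound forever, or the potential energy decays at least at the rate of a parabolic Kepler orbit, up to logarithms. The first case is characterized by an inequality at a finite time.
\end{itemize}

The proof keeps Graf's idea of a convex function which is affine where the forces are large. The new point is that this function is selected by the solution, through a variational problem. It divides space into cells, and optimality forces the mass within distance $d$ of the walls to be proportional to $d$. This compensates the Coulomb singularity, up to a logarithm.

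\medskip

Section \ref{sec:prelim} fixes the class of solutions and explains the strategy. Section \ref{sec:vel} contains the main estimate and the construction of $\nu_\infty$. Section \ref{sec:energy} deals with the energy of the clusters. In Section \ref{sec:final} we discuss optimality, extensions and what remains open.

\section{Preliminaries and general strategy}
\label{sec:prelim}

Dividing $f$, $m_\alpha$, $e_\alpha$ by the total mass and changing $\gamma$ accordingly, we may assume that the total mass is one.

We first recall some static estimates. For $g\geq0$ and $r>0$, H\"older's inequality gives
\begin{equation}
\label{ineq:near}
\int_{|x-x'|<r}\frac{g(x')}{|x-x'|}\,dx'\leq Cr^{1/5}\|g\|_{5/3},
\end{equation}
while the integral over $|x-x'|\geq r$ is at most $\|g\|_1/r$. The best choice of $r$ yields
\begin{equation}
\label{ineq:pot}
\begin{split}
\int\frac{g(x')}{|x-x'|}\,dx'&\leq C\|g\|_1^{1/6}\|g\|_{5/3}^{5/6},\\
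\iint\frac{g(x)g(x')}{|x-x'|}\,dx\,dx'&\leq C\|g\|_1^{7/6}\|g\|_{5/3}^{5/6}.
\end{split}
\end{equation}
We also have the standard inequality (see \cite{Re})
\begin{equation}
\label{ineq:rho}
\|\rho\|_{5/3}\leq C\|f\|_\infty^{2/5}\Big(\iint|v|^2f\,dx\,dv\Big)^{3/5}.
\end{equation}

\medskip

Our arguments use only the macroscopic conservation laws. To a solution of \eqref{eq:system} we associate the mass, the momentum and the kinetic stress,
\begin{equation}
\label{def:mu}
\mu_t=\rho\,dx+\sum_\alpha m_\alpha\delta_{\xi_\alpha},
\end{equation}
\begin{equation}
\label{def:Pi}
\begin{split}
j_t&=\Big(\int vf\,dv\Big)dx+\sum_\alpha m_\alpha\dot\xi_\alpha\,\delta_{\xi_\alpha},\\
\Pi_t&=\Big(\int v\otimes v\,f\,dv\Big)dx+\sum_\alpha m_\alpha\dot\xi_\alpha\otimes\dot\xi_\alpha\,\delta_{\xi_\alpha},
\end{split}
\end{equation}
and the signed measure of interacting pairs
\begin{equation}
\label{def:Gamma}
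\Gamma_t=\gamma\Big(\sigma\otimes\sigma-\sum_\alpha e_\alpha^2\,\delta_{\xi_\alpha}\otimes\delta_{\xi_\alpha}\Big),\qquad |\Gamma_t|\leq C\,\mu_t\otimes\mu_t.
\end{equation}
The kinetic and potential energies are
\begin{equation*}
K(t)=\frac12\tr\Pi_t(\R^3),\qquad W(t)=\frac12\iint\frac{d\Gamma_t(x,x')}{|x-x'|}.
\end{equation*}

Let $t_*\geq2$. By a \emph{flow} on $[t_*,\infty)$ we mean a narrowly continuous family of probability measures $\mu_t$ of the form \eqref{def:mu}, with continuous $\xi_\alpha$, together with measurable families of vector measures $j_t$ and symmetric matrix measures $\Pi_t$, with the following properties.
\begin{enumerate}
\item[(F1)] The $4\times4$ matrix measure $\mathbf P_t=\begin{pmatrix}\mu_t&j_t^{T}\\ j_t&\Pi_t\end{pmatrix}$ is positive semidefinite.
\item[(F2)] For some $\Lambda$ and all $t\geq t_*$,
\begin{equation*}
K(t)+\|\rho(t)\|_{5/3}+\iint\frac{d|\Gamma_t|}{|x-x'|}+\frac1{t^2}\int|x|^2d\mu_t\leq\Lambda.
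\end{equation*}
\item[(F3)] In the sense of distributions, $\partial_t\mu+\operatorname{div}j=0$ and $\partial_tj+\operatorname{div}\Pi=\mathcal F$, where
\begin{equation*}
\langle\mathcal F_t,b\rangle=\frac12\iint\big(b(x)-b(x')\big)\cdot k(x-x')\,d\Gamma_t(x,x').
\end{equation*}
\end{enumerate}
By (F2), the last integral converges absolutely for every Lipschitz field $b$. The flow is \emph{conservative} if $K+W$ is almost everywhere equal to a constant $H$.

From now on $C$ denotes a positive constant depending only on $\Lambda$, $\gamma$, $m_\alpha$, $e_\alpha$. We write $C_*$ if it may also depend on $t_*$.

\medskip

Call a global solution of \eqref{eq:system} \emph{regular} if $f$ is bounded and transported by the characteristics and if, on bounded time intervals, $f$ has bounded support and the point particles stay away from each other and from the plasma. Global regular solutions are provided by \cite{Pf}, \cite{Sc} for $N=0$, either sign of $\gamma$ and any $0\leq f_0\in C^1_c$, and by \cite{MMP} for repulsive point charges. Differentiation along the characteristics shows that a regular solution satisfies (F1), (F3) and conserves $H$.

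Assume that the point particles repel each other:
\begin{equation}
\label{hyp:rep}
\gamma e_\alpha e_\beta>0\quad\text{for }\alpha\neq\beta.
\end{equation}
This is no condition if $N\leq1$, and it holds in both plasma-charge models. By \eqref{ineq:pot} and \eqref{ineq:rho}, the terms of $W$ which involve the plasma are $O(K^{1/2})$, and the other terms are positive. Hence $K$ and the quantities $|\xi_\alpha-\xi_\beta|^{-1}$ are bounded. Moreover $(\int|x|^2d\mu_t)^{1/2}$ has derivative at most $(2K)^{1/2}$. So \emph{under \eqref{hyp:rep} every regular solution is a conservative flow}. For $N=0$, the results of Wang \cite{Wa} extend this conclusion to all weak solutions with $\int|x|^2f_0<\infty$ whose $L^\infty$ norm, mass and kinetic energy are locally bounded in time.

Flows also exist when the plasma is attracted by the charges and overlaps them.

\begin{prop}
\label{prop:exist}
Assume \eqref{hyp:rep}. Let $0\leq f_0\in L^1\cap L^\infty$ with $\iint(|x|^2+|v|^2)f_0<\infty$, and let the initial positions of the point particles be distinct. Then the solutions of the regularized system converge, along a subsequence, to a flow on $[2,\infty)$ whose density $f$ solves the first equation of \eqref{eq:system} in the sense of distributions.
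\end{prop}

\begin{proof}
Replace $1/|x|$ by $(|x|^2+\eps^2)^{-1/2}$, and $k$ by the corresponding smooth kernel $k^\eps$. The solution is then global and conserves $\|f\|_\infty$ and the regularized energy. The bounds just obtained hold uniformly for small $\eps$. So $\xi^\eps_\alpha$ and $\rho^\eps$ are equicontinuous in time, the latter for the narrow topology. Along a subsequence, $\xi_\alpha^\eps\to\xi_\alpha$ locally uniformly, $\rho^\eps(t)\to\rho(t)$ narrowly for each $t$, and $f^\eps$, $j^\eps$, $\Pi^\eps$ converge weakly-$*$. Properties (F1) and (F2) pass to the limit. By \eqref{ineq:near}, the pairs at a small distance $|x-x'|<r$ contribute $O(r^{1/5})$ to the force term, uniformly in $\eps$. Thus this term converges and (F3) holds. Finally $k^\eps*\sigma^\eps\to k*\sigma$ in $L^1_{\rm loc}$, which gives the equation for $f$.
\end{proof}

For these weak solutions Newton's equations for the $\xi_\alpha$ are replaced by (F3), and $\Pi$ may exceed the tensor \eqref{def:Pi} by a nonnegative defect. We do not claim that they are conservative.

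\medskip

The dynamics enters the proofs through one identity. Here $\nabla$ acts on $x$, and $D^2$ is the Hessian in $(t,x)$.

\begin{lemma}
\label{lemma:id}
Consider a flow and a compact interval $J\subset[t_*,\infty)$. Let $\Psi$ be smooth on $J\times\R^3$, with $\partial_t^i\nabla^l\Psi=O((1+|x|)^{2-l})$ for $i+l\leq2$. Then $t\mapsto\int\Psi\,d\mu_t$ has a Lipschitz derivative on $J$ and, almost everywhere,
\begin{equation}
\label{eq:id}
\begin{split}
\frac d{dt}\int\Psi\,d\mu_t&=\int\partial_t\Psi\,d\mu_t+\int\nabla\Psi\cdot dj_t,\\
\frac{d^2}{dt^2}\int\Psi\,d\mu_t&=\int D^2\Psi:d\mathbf P_t+\langle\mathcal F_t,\nabla\Psi\rangle.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
If $\Psi$ has compact support in $x$, this follows from (F3). In general multiply $\Psi$ by a cutoff $\chi(x/n)$. The growth bounds hold uniformly in $n$, and $\int|x|\,d|j_t|$ is bounded on $J$ by (F1), (F2) and the Cauchy-Schwarz inequality. So the right-hand sides are bounded on $J$ uniformly in $n$, and we conclude by dominated convergence.
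\end{proof}

We can now describe the strategy. Let $\nu_t$ be the image of $\mu_t$ under $x\mapsto y=x/t$, and set
\begin{equation*}
I_\vp(t)=\int t\,\vp(x/t)\,d\mu_t=t\int\vp\,d\nu_t.
\end{equation*}
If $\vp$ is convex, then $t\vp(x/t)$ is convex in $(t,x)$. For free motion or for repulsive forces, \eqref{eq:id} then shows that $I_\vp$ is convex, so that $I_\vp(t)/t$ has a limit. With attraction the force term can be negative and of size $1/t$. This is not integrable, and it cannot be improved in the presence of a bound cluster.

The force term does not see two particles which lie in a region where $\Psi$ is affine. For $t\approx T$ we therefore replace $t\vp(x/t)$ by a nearby piecewise affine convex function, with cells of size about $T^{2/3}$. Its gradient jumps by about $T^{-1/3}$ across the walls. Suppose that the mass within distance $d$ of the walls is $O(dT^{-2/3})$, as it would be on average for walls placed at random. Then the pairs at distance about $d$ contribute
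\begin{equation*}
T^{-1/3}\cdot\big(dT^{-2/3}\big)^2\cdot d^{-2}=T^{-5/3}
\end{equation*}
for each dyadic $d$, and this is integrable in time.

No fixed set of walls has this property at all times. We shall choose the walls at each time by maximizing a functional. The maximum gives the bound on the mass. The motion of the walls costs nothing, because a function which is touched from below by a convex function at every point is convex.

\section{Asymptotic velocities and clusters}
\label{sec:vel}

Our first result applies to every flow.

\begin{thm}
\label{thm:vel}
For every flow there is a probability measure $\nu_\infty$ on $\R^3$, with finite second moment, which has the following properties.
\begin{enumerate}
\item[(i)] For every continuous $\chi$ with at most quadratic growth,
\begin{equation*}
\lim_{t\to\infty}\int\chi(x/t)\,d\mu_t(x)=\int\chi\,d\nu_\infty.
\end{equation*}
\item[(ii)] For each $\alpha$, $\xi_\alpha(t)/t$ converges to an atom of $\nu_\infty$ of mass at least $m_\alpha$.
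\item[(iii)] Let $A\subset\R^3$ be closed, and let $M(A)=\sup_{a\in A}\nu_\infty(\{a\})$. Then
\begin{equation*}
\limsup_{t\to\infty}\iint_{x/t\in A}\frac{d|\Gamma_t|(x,x')}{|x-x'|}\leq C\,M(A)^{2/3}.
\end{equation*}
\end{enumerate}
\end{thm}

We denote the atoms of $\nu_\infty$ by $a_1,a_2,\dots$ and their masses by $M_1\geq M_2\geq\cdots$. The list may be empty, finite or infinite. Thus a cluster of mass $M_n$ stays at distance $o(t)$ from $a_nt$. By (iii), the potential energy outside arbitrarily thin cones around the first $n$ clusters is eventually at most $CM_{n+1}^{2/3}+o(1)$.

Let
\begin{equation*}
\cC=\{\vp\in C^\infty(\R^3):\ 0\leq\nabla^2\vp\leq\mathrm{Id}\},\qquad \omega(T)=T^{-2/3}\log^2T.
\end{equation*}
Theorem \ref{thm:vel} and the results of Section \ref{sec:energy} rest on the following estimate.

\begin{prop}
\label{prop:main}
For every $\vp\in\cC$ and $T\geq t_*$ there is a convex function $G$ on $[T,4T]$ such that
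\begin{equation*}
|I_\vp(t)-G(t)|\leq C\,T\omega(T),\qquad t\in[T,4T].
\end{equation*}
\end{prop}

If $\vp$ is affine then $I_\vp$ is affine, by \eqref{eq:id}. So we may assume that $\vp(0)=0$ and $\nabla\vp(0)=0$. Then $0\leq I_\vp(t)\leq Ct$, and the statement is trivial for bounded $T$. In the next two paragraphs $T$ is larger than a suitable constant.

\subsection{Preliminary estimates}

Set $L=\log T$ and
\begin{equation*}
\lambda=T^{1/3}L,\qquad g=T^{-1/3}L,\qquad \ell=T^{2/3}L,
\end{equation*}
so that
\begin{equation}
\label{eq:param}
g^2=\frac{\lambda L}T,\qquad \ell=gT,\qquad \frac g\lambda=T^{-2/3}.
\end{equation}
We also need some auxiliary parameters, whose exact values are not important:
\begin{equation*}
R=T^3,\qquad r=T^{-4},\qquad h=T^{-11},\qquad \eps=T^{-17}.
\end{equation*}
Let $Z=\{z\in T^{-1}\mathbb Z^3:|z|\leq R\}$. It has at most $CT^{12}$ elements, so that $\eps\,\#Z\leq CT^{-5}$.

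On the strip $\Omega=[T/2,5T]\times\R^3$ we define, for $\theta\in[1,\infty)^Z$,
\begin{equation*}
\begin{split}
F(t,x)&=t\,\vp(x/t),\\
P_z(t,x)&=t\,\vp(z)+\nabla\vp(z)\cdot(x-tz)+\lambda\theta_z,\\
\Psi_\theta&=\max\Big\{F,\ \max_{z\in Z}P_z\Big\}.
\end{split}
\end{equation*}
Each $P_z$ is a tangent plane of $F$, lifted by $\lambda\theta_z$. Hence $\Psi_\theta$ is convex on $\Omega$ and
\begin{equation}
\label{ineq:sandwich}
F\leq\Psi_\theta\leq F+\lambda\max_z\theta_z.
\end{equation}
Note that $|\partial_tP_z|\leq R^2$. We say that $z$ is \emph{active} at a point if $P_z=\Psi_\theta$ there. If $|x/t|\leq R-1$, some $z\in Z$ satisfies $|x/t-z|\leq1/T$, and then $P_z-F\geq\lambda-t/(2T^2)>0$. Therefore
\begin{equation}
\label{eq:active}
\text{some $z$ is active at each }(t,x)\in\Omega\text{ with }|x/t|\leq R-1.
\end{equation}

Let $\eta(\tau,u)$ be the product of standard even mollifiers supported in $|\tau|\leq h$ and $|u|\leq r$. The function $\tilde\Psi_\theta=\eta*\Psi_\theta$ is smooth and convex on $[T,4T]\times\R^3$. We introduce the functional
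\begin{equation}
\label{def:J}
\cJ(t,\theta)=\int\tilde\Psi_\theta(t,x)\,d\mu_t(x)-\lambda\eps\sum_{z\in Z}e^{\theta_z}.
\end{equation}
The maximization of $\cJ$ in $\theta$ is a form of the entropy-constrained quantization problem of information theory \cite{CLG}. By \eqref{ineq:sandwich}, $\cJ(t,\theta)\to-\infty$ as $|\theta|\to\infty$, so that the maximum is attained.

For the rest of this paragraph we fix $t_0\in[T,4T]$ and a maximizer $\theta$ of $\cJ(t_0,\cdot)$, and we write $\Psi$, $\tilde\Psi$ for $\Psi_\theta$, $\tilde\Psi_\theta$. Let $\pi$ be the image of $\eta(\tau,u)\,d\tau\,du\,d\mu_{t_0}(x)$ under $(\tau,u,x)\mapsto(t_0-\tau,x-u)$. It is a probability measure on $\Omega$, independent of $\theta$, and the first term of $\cJ(t_0,\theta)$ equals $\int\Psi_\theta\,d\pi$.

The first lemma says that little mass lies where two planes compete.

\begin{lemma}
\label{lemma:opt}
We have $\max_z\theta_z\leq CL$ and $\eps\sum_ze^{\theta_z}\leq C$. Moreover, for $\delta>0$ the set
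\begin{equation*}
S(\delta)=\{q\in\Omega:\ P_z(q)\geq\Psi(q)-\lambda\delta\ \text{ for at least two indices }z\}
\end{equation*}
satisfies
\begin{equation}
\label{ineq:margin}
\pi\big(S(\delta)\big)\leq4\delta+CT^{-5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_z$ be the set where $P_z$ is strictly larger than $F$ and than all $P_{z'}$ with $z'\neq z$, and let $p_z=\pi(V_z)$. These sets are disjoint, so that $\sum_zp_z\leq1$.

Suppose that $\theta_z>1$, and lower $\theta_z$ by a small $s>0$. Then $\Psi$ decreases by at most $\lambda s$ on $V_z$ and does not change elsewhere. By maximality, $\eps e^{\theta_z}(1-e^{-s})\leq sp_z$. Letting $s\to0$ we get $\eps e^{\theta_z}\leq p_z$. Including the case $\theta_z=1$, we have for all $z$
\begin{equation}
\label{ineq:first}
\eps e^{\theta_z}\leq p_z+e\eps.
\end{equation}
This gives the first two bounds.

To prove \eqref{ineq:margin} we may assume that $\delta\leq1/2$. Raise $\theta_z$ by $2\delta$. Then $\Psi$ decreases nowhere. It increases by $2\lambda\delta$ on $V_z$, and by at least $\lambda\delta$ on
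\begin{equation*}
S_z=\{q\notin V_z:\ P_z(q)\geq\Psi(q)-\lambda\delta\}.
\end{equation*}
By maximality and \eqref{ineq:first},
\begin{equation*}
2\delta p_z+\delta\,\pi(S_z)\leq\eps e^{\theta_z}(e^{2\delta}-1)\leq(p_z+e\eps)(2\delta+4\delta^2).
\end{equation*}
The terms $2\delta p_z$ cancel, and $\pi(S_z)\leq4\delta p_z+4e\eps$. A point belongs to at most one $V_z$, so that $S(\delta)\subset\bigcup_zS_z$. Summing over $z$ we obtain \eqref{ineq:margin}.
\end{proof}

Next we bound the slopes.

\begin{lemma}
\label{lemma:slope}
If $(t,x)\in\Omega$ and $c$ is a subgradient of $\Psi(t,\cdot)$ at $x$, then
\begin{equation}
\label{ineq:slope}
|c-\nabla\vp(x/t)|\leq Cg.
\end{equation}
For $t\in[T,4T]$ and $x,x'\in\R^3$,
\begin{equation}
\label{ineq:jump}
|\nabla\tilde\Psi(t,x)-\nabla\tilde\Psi(t,x')|\leq C\min\Big\{\frac gr\,|x-x'|,\ g+\frac{|x-x'|}T\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
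By \eqref{ineq:sandwich}, Lemma \ref{lemma:opt} and $\nabla^2F\leq\mathrm{Id}/t$, we have for every $u\in\R^3$
\begin{equation*}
F(t,x)+c\cdot u\leq\Psi(t,x+u)\leq F(t,x)+\nabla\vp(x/t)\cdot u+\frac{|u|^2}{2t}+C\lambda L.
\end{equation*}
The choice $u=t(c-\nabla\vp(x/t))$ gives $t|c-\nabla\vp(x/t)|^2\leq C\lambda L$, which is \eqref{ineq:slope} by \eqref{eq:param}.

It follows that $|\nabla\Psi(t,x)-\nabla\Psi(t,x')|\leq Cg+2|x-x'|/T$ wherever these gradients exist. Convolution with $\eta$ preserves this bound. Also, $\nabla\Psi(t,\cdot)$ oscillates by at most $Cg$ on balls of radius $r$. Since $\nabla_u\eta$ has zero integral in $u$, we get $|\nabla^2\tilde\Psi|\leq Cg/r$.
\end{proof}

Since $\partial_t\Psi=O(1+|x|^2)$ and $\nabla\Psi=O(1+|x|)$, the function $\tilde\Psi$ satisfies the hypotheses of Lemma \ref{lemma:id}.

We now translate \eqref{ineq:margin} into a bound on the mass near the walls.

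\begin{lemma}
\label{lemma:walls}
For $r\leq d\leq2\ell$ there is a closed set $A(d)\subset\R^3$ such that
\begin{equation}
\label{ineq:walls}
\mu_{t_0}\big(A(d)\big)\leq C\,d\,T^{-2/3},
\end{equation}
and such that $\nabla\tilde\Psi(t,x)=\nabla\tilde\Psi(t,x')$ whenever $x\notin A(d)$, $|x-x'|\leq d$ and $|t-t_0|\leq h$.
\end{lemma}

\begin{proof}
Consider the closed cylinder
\begin{equation*}
Q(x)=\{(t,x'):\ |t-t_0|\leq2h,\ |x'-x|\leq2d\}.
\end{equation*}
Let $A(d)$ consist of the points with $|x|\geq(R-2)t_0$, and of the points $x$ for which at least two indices are active somewhere in $Q(x)$. This set is closed, because $Z$ is finite and the cylinders are compact.

Let $|x|<(R-2)t_0$. For $(t,x')\in Q(x)$ we have
\begin{equation}
\label{ineq:cyl}
\Big|\frac{x'}t-\frac x{t_0}\Big|\leq\frac{4d}T+\frac{4Rh}T\leq9g\leq1.
\end{equation}
By \eqref{eq:active}, some index is active at each point of $Q(x)$.

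If $x\notin A(d)$, then $\Psi$ coincides with a single plane on $Q(x)$. As $d+r\leq2d$, the last assertion of the lemma follows.

If $x\in A(d)$, take any $q\in Q(x)$ and an index $z$ active at $q$. Some $z'\neq z$ is active at a point $q'\in Q(x)$. The slopes $\nabla\vp(z)$ and $\nabla\vp(z')$ are spatial subgradients of $\Psi$ at $q$ and $q'$. By \eqref{ineq:slope} and \eqref{ineq:cyl} they differ by at most $Cg$. Hence the affine function $P_{z'}-P_z$ oscillates on $Q(x)$ by at most $Cgd+8R^2h\leq Cgd$. It is nonnegative at $q'$, so that $P_{z'}(q)\geq\Psi(q)-Cgd$. This proves that $Q(x)\subset S(Cgd/\lambda)$.

Now $(t_0-\tau,x-u)\in Q(x)$ for $(\tau,u)$ in the support of $\eta$. By the definition of $\pi$, Chebyshev's inequality and \eqref{ineq:margin},
\begin{equation*}
\mu_{t_0}\big(A(d)\big)\leq\frac C{R^2}+\pi\big(S(Cgd/\lambda)\big)\leq CdT^{-2/3}+CT^{-5}.
\end{equation*}
Since $dT^{-2/3}\geq T^{-14/3}$, this is \eqref{ineq:walls}.
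\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Let $t_0\in(T,4T)$, and let $\theta$, $\tilde\Psi$ and $A(d)$ be as above. We claim that for all $t$ in a neighbourhood of $t_0$,
\begin{equation}
\label{ineq:force}
\iint\frac{|\nabla\tilde\Psi(t,x)-\nabla\tilde\Psi(t,x')|}{|x-x'|^2}\,d|\Gamma_t|\leq C_0\,T^{-5/3}L^2,
\end{equation}
where $C_0$ depends only on $\Lambda$, $\gamma$, $m_\alpha$, $e_\alpha$. The size of the neighbourhood will play no role.

Set $d_i=2^ir$ for $0\leq i\leq n$, where $n$ is the first integer with $d_n\geq\ell$. Then $n\leq CL$ and $d_n\leq2\ell$. The finitely many sets $A(d_i)$ are closed and $\mu_t$ is narrowly continuous. So \eqref{ineq:walls} implies, for $t$ close enough to $t_0$,
\begin{equation}
\label{ineq:walls2}
\mu_t\big(A(d_i)\big)\leq C\,d_i\,T^{-2/3},\qquad 0\leq i\leq n.
\end{equation}
By Lemma \ref{lemma:walls}, a pair with $|x-x'|\leq d_i$ contributes to \eqref{ineq:force} only if \emph{both} points lie in $A(d_i)$. There are three ranges of distances.

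\medskip

(a) $|x-x'|\leq r$. The set $A(r)$ has mass at most $CT^{-14/3}$, so it contains no point particle. By the first bound in \eqref{ineq:jump}, and by \eqref{ineq:pot} applied to the restriction of $\rho$ to $A(r)$, the contribution is at most
\begin{equation*}
C\,\frac gr\,\big(T^{-14/3}\big)^{7/6}=C\,T^{-16/9}L\leq CT^{-5/3}L.
\end{equation*}

(b) $d_{i-1}<|x-x'|\leq d_i$, with $1\leq i\leq n$. The numerator is at most $Cg$, by \eqref{ineq:jump} and \eqref{eq:param}. By \eqref{def:Gamma} and \eqref{ineq:walls2} the contribution is at most
\begin{equation*}
C\,\frac g{d_i^2}\,\big(d_iT^{-2/3}\big)^2=C\,T^{-5/3}L.
\end{equation*}

(c) $|x-x'|>d_n$. The numerator is at most $C|x-x'|/T$, so the contribution is at most $C/(T\ell)\leq CT^{-5/3}$.

\medskip

Adding these bounds we obtain \eqref{ineq:force}.

Since $\tilde\Psi$ is convex, $\int D^2\tilde\Psi:d\mathbf P_t\geq0$ by (F1). By \eqref{eq:id} and \eqref{ineq:force}, the function $t\mapsto\cJ(t,\theta)+C_0T^{-5/3}L^2t^2$ is convex near $t_0$. Define
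\begin{equation*}
G(t)=\max_{\theta'}\cJ(t,\theta')+C_0T^{-5/3}L^2t^2,\qquad t\in[T,4T].
\end{equation*}
By Lemma \ref{lemma:opt} the maximizers stay in a fixed compact set, so $G$ is continuous. We have just shown that at each interior point $G$ is touched from below by a locally convex function. Thus $G$ has a local supporting line at each interior point.

This implies that $G$ is convex. Otherwise the difference between $G$ and one of its chords would have a positive interior maximum. At the leftmost maximum point the local supporting line of this difference would be horizontal. The points just to its left would then be maximum points too, which is absurd.

It remains to compare $G$ with $I_\vp$. As $\eta$ is even, Taylor's formula and (F2) give $\int|\eta*F-F|\,d\mu_t\leq C$. By \eqref{ineq:sandwich} and Lemma \ref{lemma:opt},
\begin{equation*}
|G(t)-I_\vp(t)|\leq C\lambda L+CT^{1/3}L^2\leq CT\omega(T).
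\end{equation*}
Proposition \ref{prop:main} is proved.\qed

\subsection{Proof of Theorem \ref{thm:vel} completed}

For $\vp\in\cC$ consider the slope
\begin{equation*}
s_\vp(T)=\frac{I_\vp(2T)-I_\vp(T)}T=2\int\vp\,d\nu_{2T}-\int\vp\,d\nu_T,
\end{equation*}
which is bounded by (F2). The slopes of a convex function increase, so Proposition \ref{prop:main} gives $s_\vp(T')\geq s_\vp(T)-C\omega(T)$ for $T\leq T'\leq2T$. Since $\sum_{i\geq0}\omega(2^iT)\leq C\omega(T)$, the same inequality holds for all $T'\geq T$. Hence $s_\vp$ has a limit $s_\vp(\infty)$, and
\begin{equation}
\label{ineq:mono}
s_\vp(T)\leq s_\vp(\infty)+C\omega(T),\qquad T\geq t_*.
\end{equation}
The bounded function $u(t)=\int\vp\,d\nu_t$ satisfies $2u(2T)=u(T)+s_\vp(T)$. Taking upper and lower limits we find $u(t)\to s_\vp(\infty)$.

Every function in $C_c^\infty$ is a linear combination of two elements of $\cC$, and the second moments of $\nu_t$ are bounded. So $\nu_t$ converges narrowly to a probability measure $\nu_\infty$.

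To prove (i) it suffices to show that the second moments converge. Let $\vp_0=|y|^2/2$ and, for $n\geq1$, $\vp_n=n^2\big(\sqrt{1+|y|^2/n^2}-1\big)$. These functions belong to $\cC$. For $n\geq 1$ they grow linearly, and they increase to $\vp_0$ as $n\to\infty$. By \eqref{ineq:mono},
\begin{equation*}
s_{\vp_n}(T)\leq\int\vp_n\,d\nu_\infty+C\omega(T)\leq\int\vp_0\,d\nu_\infty+C\omega(T).
\end{equation*}
Letting $n\to\infty$ and then $T\to\infty$ we get $\lim_t\int\vp_0\,d\nu_t\leq\int\vp_0\,d\nu_\infty$. The opposite inequality holds by lower semicontinuity.

\medskip

To prove (ii), observe that $\xi_\alpha(t)/t$ is bounded and continuous. Each of its limit points is an atom of $\nu_\infty$ of mass at least $m_\alpha$. The set of limit points is therefore finite and connected, so it is a single point.

\medskip

We turn to (iii). If $M(A)\geq m_\alpha$ for some $\alpha$, the bound follows from (F2). Otherwise fix $D>0$. We have
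\begin{equation}
\label{ineq:balls}
\limsup_{t\to\infty}\ \sup_{x\in tA}\mu_t\big(B(x,6D)\big)\leq M(A).
\end{equation}
Indeed, suppose that $t_n\to\infty$ and that the balls $B(x_n,6D)$ have mass at least $m>0$ at time $t_n$. Then $x_n/t_n$ is bounded, and its limit points are atoms of mass at least $m$.

Divide $\R^3$ into cubes $Q$ of side $D$, keep those which meet $tA$, and let $Q^*$ be the concentric cubes of side $3D$. By \eqref{ineq:balls}, for large $t$ the $Q^*$ contain no point particle. By \eqref{ineq:pot} and the Cauchy-Schwarz inequality, the pairs with $|x-x'|\leq D$ contribute at most
\begin{equation*}
C\sum_Q\mu_t(Q^*)^{7/6}\Big(\int_{Q^*}\rho^{5/3}\Big)^{1/2}\leq C\sup_Q\mu_t(Q^*)^{2/3}.
\end{equation*}
The other pairs contribute at most $C/D$. We conclude by letting $t\to\infty$ and then $D\to\infty$.\qed

\section{The energy of the clusters}
\label{sec:energy}

In this section the flow is conservative. With $y=x/t$, let
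\begin{equation*}
\Theta_t=\Pi_t-j_t\otimes y-y\otimes j_t+(y\otimes y)\,\mu_t,
\end{equation*}
which is positive semidefinite by (F1). The kinetic and total energies relative to the uniform expansion $v=x/t$ are
\begin{equation*}
\Kp(t)=\frac12\tr\Theta_t(\R^3),\qquad \cE(t)=\Kp(t)+W(t).
\end{equation*}
For a regular solution,
\begin{equation}
\label{eq:Kp}
\Kp(t)=\frac12\iint\Big|v-\frac xt\Big|^2f\,dx\,dv+\frac12\sum_\alpha m_\alpha\Big|\dot\xi_\alpha-\frac{\xi_\alpha}t\Big|^2.
\end{equation}
The distributions of $\Kp$ and $W$ in the variable $y$ are the measures $\kappa_t$ and $w_t$ given by
\begin{equation*}
\int\chi\,d\kappa_t=\frac12\int\chi(x/t)\,d\tr\Theta_t,\qquad \int\chi\,dw_t=\frac12\iint\frac{\chi(x/t)}{|x-x'|}\,d\Gamma_t.
\end{equation*}
We write $\langle u\rangle_T=T^{-1}\int_{t_*}^Tu(t)\,dt$ for time averages. Finally we define the \emph{binding energy} $B$ by
\begin{equation*}
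H=\frac12\int|y|^2\,d\nu_\infty-B.
\end{equation*}
We shall see that $\cE$ has a continuous representative, and we always use it.

\begin{thm}
\label{thm:virial}
For every conservative flow, $B\geq0$ and the following statements hold.
\begin{enumerate}
\item[(i)] $\cE(t)\to-B$ as $t\to\infty$, and for all $t\geq t_*$
\begin{equation}
\label{ineq:irrev}
\cE(t)\geq-B-C_1\,t^{-1/3}\log t,
\end{equation}
where $C_1$ depends only on $\Lambda$, $\gamma$, $m_\alpha$, $e_\alpha$.
\item[(ii)] As $T\to\infty$,
\begin{equation*}
\langle\Kp\rangle_T\to B,\qquad\langle W\rangle_T\to-2B,\qquad\langle K\rangle_T\to H+2B.
\end{equation*}
\item[(iii)] Every sequence of times $T\to\infty$ has a subsequence along which, narrowly,
\begin{equation*}
\langle\kappa\rangle_T\to\sum_nB_n\delta_{a_n},\qquad\langle w\rangle_T\to-2\sum_nB_n\delta_{a_n},
\end{equation*}
with $B_n\geq0$ and $\sum_nB_n=B$. If $\gamma>0$, then $B_n=0$ unless $a_n$ is the asymptotic velocity of a point particle with $e_\alpha<0$.
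\end{enumerate}
\end{thm}

Statement (iii) is the virial theorem for each cluster. It also says that $v-x/t$ tends to zero in the mean on the diffuse part of the matter. Inequality \eqref{ineq:irrev} says that binding is irreversible: if $\cE$ is negative at a late time, its limit can be only slightly larger.

\begin{thm}
\label{thm:alt}
Every conservative flow is of exactly one of the following two types.
\begin{enumerate}
\item[(a)] \emph{Permanent binding:} $B>0$. Then $\langle W\rangle_T\to-2B$, and there is a cluster of mass $M_1\geq B^{3/2}/C$.
\item[(b)] \emph{Total dispersion:} $B=0$. Then
\begin{equation}
\label{ineq:decay}
\big\langle\Kp+|W|\big\rangle_T\leq C_*\,T^{-2/3}\log^2T,\qquad T\geq t_*.
\end{equation}
If the flow comes from a regular solution, then each point particle and $f_0$-almost every characteristic has an asymptotic velocity $a$, and its position is
\begin{equation*}
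at+O\big(t^{2/3}\log^2t\big).
\end{equation*}
\end{enumerate}
Case (a) occurs if and only if $\cE(T)<-C_1T^{-1/3}\log T$ for some $T\geq t_*$.
\end{thm}

We need to know that the derivative of $I_\vp$ converges too.

\begin{lemma}
\label{lemma:der}
For $\vp\in\cC$ we have $I_\vp'(T)\to\int\vp\,d\nu_\infty$ as $T\to\infty$, and
\begin{equation*}
I_\vp'(T)\leq\int\vp\,d\nu_\infty+C\omega(T)^{1/2},\qquad T\geq t_*.
\end{equation*}
\end{lemma}

\begin{proof}
Lemma \ref{lemma:id} with $\Psi=t\vp(x/t)$ gives
\begin{equation}
\label{eq:I2}
tI_\vp''=\int\nabla^2\vp(x/t):d\Theta_t+\frac t2\iint\big(\nabla\vp(x/t)-\nabla\vp(x'/t)\big)\cdot k(x-x')\,d\Gamma_t.
\end{equation}
By (F2), $|I_\vp''|\leq C/t$. Thus for $0<\delta\leq1$ the quotient
\begin{equation*}
\frac{I_\vp(T+\delta T)-I_\vp(T)}{\delta T}
\end{equation*}
differs from $I'_\vp(T)$ by at most $C\delta$. By Theorem \ref{thm:vel}(i), it tends to $\int\vp\,d\nu_\infty=s_\vp(\infty)$ as $T\to\infty$. This proves the convergence. By Proposition \ref{prop:main} and \eqref{ineq:mono}, the quotient is at most
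\begin{equation*}
s_\vp(T)+C\omega(T)/\delta\leq s_\vp(\infty)+C\omega(T)/\delta.
\end{equation*}
It remains to take $\delta=\min\{1,\omega(T)^{1/2}\}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:virial}.}
Let $I=I_{\vp_0}$, where $\vp_0=|y|^2/2$. By \eqref{eq:id} and \eqref{eq:I2}, almost everywhere
\begin{equation}
\label{eq:I0}
I'=K-\Kp=H-\cE,\qquad tI''=2\Kp+W=\Kp+\cE.
\end{equation}
The first identity gives the continuous representative of $\cE$ and, together with Lemma \ref{lemma:der}, proves (i). The two identities imply $(t\cE)'=-\Kp$. This is the pseudo-conformal identity of \cite{IR}, \cite{Pe}, a form of the cosmic energy equation \cite{La}. Hence
\begin{equation}
\label{eq:LI}
\cE(T)=\frac{t_*\cE(t_*)}T-\langle\Kp\rangle_T.
\end{equation}
It follows that $\langle\Kp\rangle_T\to B$, and so $B\geq0$. Since $W=\cE-\Kp$ and $K=H-W$, we obtain (ii).

For (iii), let $\mathcal W_t$ be the matrix measure defined like $w_t$, with the additional factor $(x-x')\otimes(x-x')/|x-x'|^2$. Its trace is $w_t$. Let $\hat w_t$ be defined like $w_t$, with $|\Gamma_t|$ in place of $\Gamma_t$. It dominates $\mathcal W_t$. Let $\Theta_t^y$ be the image of $\Theta_t$ under $x\mapsto x/t$. Along a subsequence, the averages of $\Theta^y_t$, $\mathcal W_t$, $\hat w_t$ converge vaguely to finite measures $\Theta$, $\mathcal W$, $\hat w$. Set $\kappa=\frac12\tr\Theta$ and $w=\tr\mathcal W$.

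We use Theorem \ref{thm:vel}(iii) twice. With $A$ the exterior of a large ball, it shows that the averages of $\hat w_t$ and $\mathcal W_t$ converge narrowly. In particular $w(\R^3)=-2B$. With $A$ the complement of small open balls around $a_1,\dots,a_n$, whose radii we then let tend to zero, it shows that $\hat w(\R^3\setminus\{a_1,\dots,a_n\})\leq CM_{n+1}^{2/3}$. Here $M_{n+1}=0$ if there are only $n$ atoms. So $w$ is carried by the points $a_n$.

Now let $\vp\in C_c^\infty$. By linearity, Lemma \ref{lemma:der} gives
\begin{equation*}
\langle tI_\vp''\rangle_T=I_\vp'(T)-\frac{I_\vp(T)}T+o(1)\to0.
\end{equation*}
By Taylor's formula, the last term of \eqref{eq:I2} equals $\int\nabla^2\vp:d\mathcal W_t+O(1/t)$. Therefore
\begin{equation*}
\int\nabla^2\vp:d(\Theta+\mathcal W)=0.
\end{equation*}
Take $\vp(y)=\delta^2\chi((y-a_n)/\delta)$, where $\chi\in C_c^\infty$ equals $|y|^2/2$ near the origin, and let $\delta\to0$. By dominated convergence, $2\kappa(\{a_n\})+w(\{a_n\})=0$. Set $B_n=\kappa(\{a_n\})\geq0$. Then $\sum_nB_n=-w(\R^3)/2=B$. The total mass of $\langle\kappa\rangle_T$ also tends to $B$. So $\kappa$ has no other part, and the convergence is narrow.

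Finally let $\gamma>0$. The negative part of $\Gamma_t$ is then carried by pairs which contain a point particle with $e_\alpha<0$. If $a_n$ is not the asymptotic velocity of such a particle, the negative part of $w_t$ is $O(1/t)$ in a neighbourhood of $a_n$. Hence $w(\{a_n\})\geq0$, and $B_n=0$.\qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:alt}.}
Theorem \ref{thm:vel}(iii) with $A=\R^3$ and Theorem \ref{thm:virial}(ii) give $B\leq CM(\R^3)^{2/3}$. This proves (a). The final criterion follows from Theorem \ref{thm:virial}(i).

Suppose that $B=0$, that is, $s_{\vp_0}(\infty)=H$. By \eqref{eq:I0} and \eqref{ineq:mono},
\begin{equation*}
-\frac1T\int_T^{2T}\cE(t)\,dt=s_{\vp_0}(T)-H\leq C\omega(T).
\end{equation*}
We insert \eqref{eq:LI} and use that $\langle\Kp\rangle_t\geq\frac12\langle\Kp\rangle_T$ for $t\in[T,2T]$. This gives $\langle\Kp\rangle_T\leq C_*\omega(T)$. By \eqref{eq:LI} again, $|\cE(t)|\leq C_*\omega(t)$. Since $|W|\leq|\cE|+\Kp$, we obtain \eqref{ineq:decay}.

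For a regular solution, let $X(t)$ be a characteristic or the trajectory of a point particle, and set
\begin{equation*}
D_i=\int_{2^i}^{2^{i+1}}\Big|\frac d{dt}\frac{X(t)}t\Big|\,dt=\int_{2^i}^{2^{i+1}}\Big|\dot X(t)-\frac{X(t)}t\Big|\,\frac{dt}t.
\end{equation*}
By the Cauchy-Schwarz inequality, \eqref{eq:Kp} and \eqref{ineq:decay}, the integral of $D_i^2$ with respect to the initial mass distribution is at most $C_*2^{-2i/3}i^2$ for large $i$. So $\sum_i2^{2i/3}i^{-4}D_i^2$ is finite for almost every characteristic and for every point particle. For these trajectories $D_i=O(2^{-i/3}i^2)$. Hence $X(t)/t$ has a limit $a$, and $|X(t)/t-a|=O(t^{-1/3}\log^2t)$.\qed

\medskip

Since $C_1$ does not depend on $t_*$, the criterion can also be read on the initial datum.

\begin{cor}
\label{cor:data}
Let $N=0$, $\gamma<0$ and $\Lambda_0>0$. There is $C_2=C_2(\gamma,\Lambda_0)$ with the following property. Let $f_0\in C_c^1$ be a probability density with $\|f_0\|_\infty+\iint|v|^2f_0\leq\Lambda_0$. If for some $T\geq2$
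\begin{equation}
\label{ineq:data}
\frac12\iint\Big|v-\frac xT\Big|^2f_0\,dx\,dv+W(0)<-C_2\,T^{-1/3}\log T,
\end{equation}
then the solution with datum $f_0$ is of type (a).
\end{cor}

\begin{proof}
Prescribe the datum at time $t_*=T$. A translation of time changes neither $\nu_\infty$ nor $B$. Since the left-hand side of \eqref{ineq:data} is negative, \eqref{ineq:pot} and \eqref{ineq:rho} bound $T^{-2}\iint|x|^2f_0$ in terms of $\gamma$ and $\Lambda_0$. So (F2) holds on $[T,\infty)$ with $\Lambda=\Lambda(\gamma,\Lambda_0)$, and Theorem \ref{thm:alt} applies.
\end{proof}

As $T\to\infty$, condition \eqref{ineq:data} reduces to the classical condition $H<0$. But it also holds, for large $T$, for any finite family of clouds of negative internal energy which have velocities $u_i$ and are placed at the points $Tu_i$. The energy of such a family in its centre of mass frame can be arbitrarily large. The condition is clearly stable under small perturbations of $f_0$.

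\section{Final remarks and comments}
\label{sec:final}

The exponent $2/3$ in \eqref{ineq:decay} cannot be improved for conservative flows. It is attained by two point masses on a parabolic orbit. It is also attained with $N=0$ by Kurth's solution of zero energy \cite{Ku}, \cite{Re}. This is a homogeneous ball whose radius grows like $t^{2/3}$, so that $\nu_\infty=\delta_0$, $B=0$ and $|W|$ is of order $t^{-2/3}$. Its density $f$ is unbounded, but it defines a conservative flow. We do not know whether a logarithmic factor is needed.

\medskip

For the purely repulsive solutions of \cite{MMP} we have $W\geq0$, and \eqref{eq:LI} alone gives $\Kp+W=O(1/t)$, as in \cite{IR}, \cite{Pe}. Now $tW$ is the Coulomb energy of the configuration in the variable $x/t$. It follows that the point charges have distinct asymptotic velocities and that the plasma contributes no atom to $\nu_\infty$. The clusters are then exactly the point charges. Proposition \ref{prop:main} is needed only when some of the forces are attractive.

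\medskip

The method is not tied to system \eqref{eq:system}. Except in the last assertion of Theorem \ref{thm:virial}, the form of $\Gamma$ was used only through the inequality in \eqref{def:Gamma}. So the results also hold for the total mass distribution of a plasma with several species and charges of both signs.

Theorem \ref{thm:vel} holds as well for the Schr\"odinger-Newton equation $i\partial_t\psi=-\frac12\Delta\psi+\gamma(|x|^{-1}*|\psi|^2)\psi$, for all normalized data in $H^1$ with finite variance. There $\rho=|\psi|^2$, $j=\operatorname{Im}(\bar\psi\nabla\psi)$ and $\Pi=\operatorname{Re}(\nabla\bar\psi\otimes\nabla\psi)$ satisfy (F1) and (F2), and the second identity in \eqref{eq:id} has the additional term $-\frac14\int\Delta^2\Psi\,d\mu_t$. Take $r=T^{1/3}$ in Section \ref{sec:vel}. The new term is then at most $Cgr^{-3}\mu_t(A(r))\leq CT^{-5/3}L$, and the range (a) contributes $C(g/r)(rT^{-2/3})^{7/6}=CT^{-19/18}L$. So Proposition \ref{prop:main} holds with $\omega(T)=T^{-1/18}\log T$, which suffices.

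\medskip

Several questions remain open. We say nothing about the internal dynamics of a cluster beyond the virial theorem. Convergence to a steady state is false in the class of flows, since Kurth's family also contains periodic solutions. We have not proved that the individual energies $B_n$ are independent of the subsequence, nor that the diffuse part of $\nu_\infty$ is absolutely continuous. Finally, when $B>0$ our results concern the mass distribution and the point particles. In that case we do not know whether almost every characteristic has an asymptotic velocity.

\end{document}
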